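\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\relu}{\mathrm{ReLU}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\op}{\mathrm{op}}

\title{Learning Sums of ReLUs in Polynomial Time\\ using Approximate Feature Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A neural network with one hidden layer is a weighted point set on a sphere, and on Gaussian inputs the $L_2$ distance between two networks is a kernel distance between their point sets. A well-known open question asks whether a sum of $k$ ReLUs on $\R^d$ with positive weights can be learned from Gaussian examples, to error $\eps$, in time $\poly(d,k,1/\eps)$. Earlier algorithms are quasi-polynomial in $k$ or exponential in a power of $1/\eps$.

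We answer this question affirmatively, and prove more.
\begin{inparaenum}[(i)]
\item Positive sums of ReLUs can be learned in time $\poly(d,1/\eps)$, with no dependence on $k$, from a number of examples linear in $d$.
\item A network with $q$ negative weights, any number of positive weights, and total absolute weight at most $1$ can be learned in time $(d/\eps)^{O(q+1)}$.
\item For positive sums of other activations, the dependence on the Hermite degree drops from exponential to polynomial.
\end{inparaenum}
The algorithms build a small feature space adapted to the unknown network. They reach this space through random features whose variance does not grow with the degree.
\end{abstract}

\section{Introduction}

Let $\sigma:\R\to\R$ be an activation function, the main case being $\relu(z)=\max(z,0)$. Unit vectors $v_1,\dots,v_k\in\R^d$ and real weights $w_1,\dots,w_k$ define the \emph{network}
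\begin{equation}\label{eq:net}
F(x)=\sum_{i=1}^k w_i\,\sigma(\IP{v_i}{x}).
\end{equation}
A learner sees examples $(x,F(x))$ with $x\sim N(0,I_d)$. It must return an efficiently computable function $\tilde F$ with $\E(\tilde F(x)-F(x))^2\le\eps^2W^2$, where $W=\sum_i|w_i|$. When $\sigma=\relu$ and all weights are positive, $F$ is called a \emph{sum of ReLUs}. In that case $W$ is within a constant factor of the $L_2$ norm of $F$.

\paragraph{Motivation.}
This is a basic test case for the theory of learning neural networks. Polynomially many examples suffice, so the difficulty is computational. Polynomial time is known when the $v_i$ are linearly independent and well conditioned~\cite{GLM,BJW}, which forces $k\le d$.

With arbitrary directions and signs, a series of papers~\cite{CDGKM,CN,DKschur} has reached time $(dk/\eps)^{O(k)}$. Polynomial time is unlikely here. Correlational statistical query algorithms need complexity $d^{\Omega(k)}$~\cite{DKKZ}, and there is cryptographic evidence of hardness~\cite{LZZ}.

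These lower bounds use weights of both signs. Chen, Klivans and Meka~\cite{CKM} singled out a polynomial-time algorithm for positive weights as a major open question. Diakonikolas, Kane, Kontonis and Zarifis~\cite{DKKZ} achieved time $\poly(d/\eps)+(k/\eps)^{O(k^2)}$. The best bounds we know of are both due to Diakonikolas and Kane~\cite{DKcover,DKimplicit}:
\[
\poly(d)\,(k/\eps)^{O(\log^2k)}\qquad\text{and}\qquad\poly(d,k)\,2^{\poly(1/\eps)}.
\]
Neither is polynomial when $\eps=1/k$.

Our approach resembles the work of Joshi, Kommaraju, Phillips and Venkatasubramanian~\cite{JKPV} on comparing shapes. They lift a weighted point set to one vector in a Hilbert space, and then replace that space by a finite-dimensional one in which the kernel distance is nearly unchanged. They obtain it either from a truncated Taylor series or from random features~\cite{RR}. A network is a weighted point set, and learning it means approximating its lifted vector. Two things differ from their setting. The truncated series has $d^{\poly(1/\eps)}$ coordinates, and the points $v_i$ are never observed.

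\paragraph{Our work.}
We settle the question, with bounds that do not depend on the width $k$.
\begin{inparaenum}[(i)]
\item Every sum of ReLUs can be learned from $d\cdot\poly(1/\eps)$ examples in time $\poly(d,1/\eps)$ (Theorem~\ref{thm:positive}).
\item Every ReLU network with at most $q$ negative weights can be learned in time $(d/\eps)^{O(q+1)}$ (Theorem~\ref{thm:relu}). So the exponent in~\cite{DKschur} need only count the neurons of one sign.
\item For positive sums of an activation that is concentrated on Hermite degrees up to $T$, and whose even Hermite coefficients up to degree $2T$ have size at least $\delta$, we obtain time $\poly(d,T,1/\eps,1/\delta)$ (Theorem~\ref{thm:general}). The bound in~\cite{DKimplicit} is $\poly(d,k,1/\eps,1/\delta)\,2^{O(T)}$.
\end{inparaenum}
All three results allow noisy labels and a small amount of misspecification. As in~\cite{DKimplicit,DKschur}, the learner is improper. It outputs an arithmetic circuit for a polynomial, and not a network.

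We follow the framework of Liu and Li~\cite{LL} and of Diakonikolas and Kane~\cite{DKimplicit}, in which a high-order moment tensor is projected one factor at a time. We add two tools to it. One is an unbiased estimator of the $t$th Hermite tensor that is compatible with such projections and has variance at most $2$ in every direction, in place of $2^{O(t)}$. The other is an analysis of the projections that does not require the moments to have low rank, and that tolerates negative weights.

\section{Preliminaries}

\paragraph{Definitions.}
Write $\gamma=N(0,I_d)$ and let $\|\cdot\|_2$ be the norm of $L_2(\gamma)$. For vectors, matrices and tensors, $\|\cdot\|$ is the Euclidean norm of the entries. The operator and nuclear norms of a matrix are $\|\cdot\|_\op$ and $\|\cdot\|_*$, so that $\|Z\|^2\le\|Z\|_\op\|Z\|_*$. Running times count real arithmetic operations, and Gaussian sampling and symmetric eigendecomposition are available as usual.

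We record the neurons in a finite signed measure $\mu$ on the unit sphere, and put
\[
F(x)=F_\mu(x)=\int\sigma(\IP vx)\,d\mu(v),\qquad M_t=\int v^{\otimes t}\,d\mu(v).
\]
The total variation of $\mu$ is $W$. We assume that the negative part of $\mu$ is supported on at most $q$ points. The positive part is arbitrary.

The $t$th \emph{Hermite tensor} is $H_t(x)=\E_{g\sim\gamma}(x+\mathrm{i}g)^{\otimes t}/\sqrt{t!}$. We use the following standard facts. For a unit vector $v$ we have $\IP{v^{\otimes t}}{H_t(x)}=h_t(\IP vx)$, where $h_t$ is the orthonormal Hermite polynomial. The functions $\IP{B}{H_t}$ of different degrees are orthogonal, and $\|\IP{B}{H_t}\|_2=\|\Sym B\|\le\|B\|$. Every $f\in L_2(\gamma)$ satisfies
\[
f=\sum_t\IP{\hat f_t}{H_t},\qquad\|f\|_2^2=\sum_t\|\hat f_t\|^2,\qquad\text{where }\hat f_t=\E[f(x)H_t(x)].
\]

\paragraph{From networks to kernels.}
Expand $\sigma=\sum_tc_th_t$. Then
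\begin{equation}\label{eq:lift}
\hat F_t=c_tM_t .
\end{equation}
The kernel $K(v,v')=\sum_tc_t^2\IP v{v'}^t$ has the lifting map $\phi(v)=(c_tv^{\otimes t})_{t\ge0}$. By~\eqref{eq:lift}, the lifted vector $\Phi(\mu)=\int\phi\,d\mu$ is the Hermite expansion of $F_\mu$. Hence $\|F_\mu-F_\nu\|_2=\|\Phi(\mu)-\Phi(\nu)\|$, which is the kernel distance between $\mu$ and $\nu$. For the ReLU, $K$ is a multiple of the arc-cosine kernel~\cite{CS}.

\paragraph{Examples.}
The network~\eqref{eq:net} has $\mu=\sum_iw_i\delta_{v_i}$. Continuous measures give further sums of ReLUs. For instance, for any matrix $A$ and $1<p\le2$, the $\ell_p$ norm of $Ax$ is proportional to $\E_\theta|\IP{A^\top\theta}{x}|$, where $\theta$ has independent symmetric $p$-stable entries. Our results apply to these functions with $q=0$.

\paragraph{ReLU properties.}
We need the Hermite coefficients to decay, but not too quickly.

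\begin{lemma}[Polynomial Decay]\label{lem:relu}
For $\sigma=\relu$ we have $\sum_tc_t^2=1/2$, and $c_t=0$ for odd $t\ge3$. For even $t\ge2$ we have $c_t^2\ge1/(2\pi t^3)$. For $T\ge1$ we have $\sum_{t>T}c_t^2\le1/T$.
\end{lemma}
\begin{proof}
The first two claims follow from $\relu(z)=(z+|z|)/2$. For $t\ge2$, two Gaussian integrations by parts give $c_t=h_{t-2}(0)/\sqrt{2\pi t(t-1)}$. The other claims follow because $h_{2j}(0)^2=\binom{2j}{j}4^{-j}$ lies between $1/(2j+1)$ and $1$.
\end{proof}

\subsection{Problem Transformations}

\paragraph{Normalizing the weights.}
The ReLU is positively homogeneous, so the lengths of its hidden vectors can be moved into the weights. Dividing the labels by $W$, or by an upper bound on it, we assume from now on that $W\le1$. Thus $\|M_t\|\le1$ for all $t$.

For a sum of ReLUs, $W/\sqrt{2\pi}=\E F\le\|F\|_2\le W/\sqrt2$. So our error bounds are relative to $\|F\|_2$, and $O(1)$ noiseless examples determine $W$ within a factor of two with probability $0.99$.

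\paragraph{Allowing noise.}
We let the examples be independent copies of any pair $(x,y)$ such that
\begin{equation}\label{eq:model}
x\sim\gamma,\qquad\E y^4\le\Lambda^4,\qquad\|f-F\|_2\le\zeta,\quad\text{where }f(x)=\E[y\mid x].
\end{equation}
The bound $\Lambda\ge1$ is given to the learner. Noiseless examples of a ReLU network have $\Lambda=2$ and $\zeta=0$.

\paragraph{Representing projections by chains.}
A \emph{chain} of length $t$ and width $D$ is a list of matrices $U_s\in\R^{D_s\times D_{s-1}d}$, $1\le s\le t$, each with orthonormal rows, where $D_0=1$ and all $D_s\le D$. It defines
\[
Q_0=1,\qquad Q_s=U_s(Q_{s-1}\otimes I_d):(\R^d)^{\otimes s}\to\R^{D_s}.
\]
We call $Q_t$ a \emph{chain map}, and we store only the matrices $U_s$. This is the tensor-train format~\cite{Ose}, which is also the representation used in~\cite{LL,DKimplicit}. The rows of $Q_t$ are orthonormal, so $Q_t^\top Q_t$ is an orthogonal projection.

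The identity on $(\R^d)^{\otimes j}$ is a chain map of width $d^j$. If $Q$ and $Q'$ are chain maps of widths $D$ and $D'$, then $Q\otimes Q'$ is one of width $DD'$. To see this, follow the matrices of $Q$ by the matrices $I\otimes U'_s$.

\section{Approximating the Lifting Map I: Random Features}\label{sec:features}

Let $Q$ be a chain map of length $t$. We want to estimate $Q\hat f_t=\E[y\,QH_t(x)]$ without writing down the $d^t$ entries of $H_t(x)$. It is easy to apply $Q$ to a product of vectors, so the definition of $H_t$ already gives an unbiased estimator. Its second moment in a fixed direction can be $2^t$, however, and we need $t=\poly(1/\eps)$.

Instead we split $x$ into many more than $t$ independent pieces, and sum over all increasing $t$-tuples of pieces. This is a discrete form of It\^o's representation of Hermite polynomials as iterated integrals~\cite{Ito}. The sum has exponentially many terms, but its image under $Q$ can be found by a dynamic program of the kind used for path signatures~\cite{KO,TBO}.

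\paragraph{Construction.}
For $t\ge1$ let $n=t^2$. Draw $z=(z_1,\dots,z_n)$ independently from $\gamma$, and let $\bar z$ be their average. Define
\[
g_l=\frac{x}{\sqrt n}+z_l-\bar z,\qquad
S_t(x,z)=\frac{n^{t/2}}{\binom nt\sqrt{t!}}\sum_{1\le l_1<\dots<l_t\le n}g_{l_1}\otimes\cdots\otimes g_{l_t}.
\]
Put $S_0=1$.

\begin{lemma}\label{lem:features}
The random tensor $S_t$ has the following properties.
\begin{compactenum}[(a)]
\item $\E_zS_t(x,z)=H_t(x)$ for every $x$.
\item If $x\sim\gamma$ is independent of $z$, then $\E\IP{B}{S_t(x,z)}^2\le2\|B\|^2$ for every tensor $B$, symmetric or not.
\item If $Q$ is a chain map of length $t\ge1$ and width $D$, then $QS_t(x,z)$ can be computed in time $O(t^3D^2d)$.
\end{compactenum}
\end{lemma}
\begin{proof}
The case $t=0$ is trivial, so let $t\ge1$.

(a) Write $\sqrt n\,g_l=x+\xi_l$. The vectors $\xi_l$ are centered and jointly Gaussian, and $\E\xi_l\xi_{l'}^\top=-I_d$ for $l\ne l'$. Fix $l_1<\dots<l_t$. By Wick's formula, the $(a_1,\dots,a_t)$ entry of $\E\bigotimes_j(x+\xi_{l_j})$ is a sum over the partial matchings of $\{1,\dots,t\}$. Each unmatched $j$ contributes a factor $x_{a_j}$. Since the $l_j$ are distinct, each matched pair $\{j,j'\}$ contributes $-\mathbf 1[a_j=a_{j'}]$. Wick's formula gives the same sum for $\E(x+\mathrm ig)^{\otimes t}$. So each of the $\binom nt$ summands of $S_t$ has mean $n^{-t/2}\sqrt{t!}\,H_t(x)$.

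(b) Now the $g_l$ are centered and jointly Gaussian, with $\E g_lg_{l'}^\top=(1/n+\mathbf 1[l=l']-1/n)I_d$. Hence they are independent samples of $\gamma$. Each variable $\IP{B}{g_{l_1}\otimes\cdots\otimes g_{l_t}}$ therefore has second moment $\|B\|^2$. Two such variables with different index sets are orthogonal, since some $g_l$ occurs linearly in one and is absent from the other. Thus
\[
\E\IP B{S_t}^2=\frac{n^t}{\binom nt\,t!}\|B\|^2=\frac{\|B\|^2}{\prod_{j<t}(1-j/n)}\le\frac{\|B\|^2}{1-t(t-1)/(2n)}\le2\|B\|^2 .
\]

(c) Let $e_{l,s}=Q_s\sum_{l_1<\dots<l_s\le l}g_{l_1}\otimes\cdots\otimes g_{l_s}$. Here $e_{l,0}=1$, and $e_{0,s}=0$ for $s\ge1$. Separating the tuples with $l_s=l$ gives
\[
e_{l,s}=e_{l-1,s}+U_s(e_{l-1,s-1}\otimes g_l).
\]
There are $nt$ updates, each costing $O(D^2d)$, and $QS_t$ is a known multiple of $e_{n,t}$.
\end{proof}

Averaging these features against truncated labels gives access to any chain projection of the lifted vector.

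\begin{theorem}\label{thm:estimate}
Given a chain map $Q$ of length $t$ and width $D$, and $\alpha\in(0,1)$, we can compute a vector $b$ with $\E\|b-Q\hat f_t\|^2\le\alpha^2$, using $O(\Lambda^4D/\alpha^4)$ examples and time $\poly(d,t,D,\Lambda,1/\alpha)$.
\end{theorem}
\begin{proof}
Let $L=2\Lambda^2/\alpha$ and $y'=y\,\mathbf 1[|y|\le L]$, so that $\E(y-y')^2\le\Lambda^4/L^2=\alpha^2/4$. Let $b$ be the average of $N$ independent copies of $y'QS_t(x,z)$. By Lemma~\ref{lem:features}(a), $\E[y\,QS_t]=Q\hat f_t$. For a unit vector $u$, Lemma~\ref{lem:features}(b) and Cauchy--Schwarz give
\[
\big(\E[(y-y')\IP{Q^\top u}{S_t}]\big)^2\le\alpha^2/2 .
\]
So the squared bias of $b$ is at most $\alpha^2/2$. Its total variance is at most $L^2\,\E\|QS_t\|^2/N\le2L^2D/N$. Take $N=\lceil4L^2D/\alpha^2\rceil$.
\end{proof}

\section{Approximating the Lifting Map II: A Small Feature Space}\label{sec:space}

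We now find a chain whose projections nearly preserve $M_1,\dots,M_T$.

\emph{The earlier analyses keep every $v_i^{\otimes s}$ of non-negligible weight close to a subspace of dimension $k$. We cannot hope for this. The measure $\mu$ may be continuous, and neurons of opposite signs may cancel in the moments that we observe. We show instead that a direction discarded at step $s$ has little effect on any later moment.}

\subsection{From Low Moments to High Moments}

For a positive measure this will be the Cauchy--Schwarz inequality. For negative points we first interpolate, using a tensor form of the Newton--Kergin formula~\cite{Ker}, so that the remainder vanishes on them. Wu and Yang~\cite{WY} compare one-dimensional mixing distributions in a related way.

\begin{lemma}\label{lem:extrapolate}
Let $\tau$ be a signed measure on the unit sphere with total variation at most $1$, whose negative part is supported on unit vectors $u_1,\dots,u_m$, where $m\ge0$. Let $\eta\le1$, and let $p$ be a continuous function such that
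\[
\Big\|\int p(v)\,v^{\otimes j}d\tau\Big\|\le\eta\quad(0\le j<m),\qquad
\Big\|\int p(v)^2\,v^{\otimes j}d\tau\Big\|\le\eta\quad(0\le j\le m).
\]
Then for all $T\ge1$ and $0\le r\le T$,
\[
\Big\|\int p(v)\,v^{\otimes r}d\tau\Big\|\le2(2T)^m\sqrt\eta .
\]
If $m=0$, the same holds for measures on the unit ball.
\end{lemma}
\begin{proof}
If $m=0$, the left side is at most $\int|p|\,d\tau\le\sqrt\eta$. Let $m\ge1$.

Expand $v^{\otimes r}$ by scanning its factors from left to right, with a counter $j$ that starts at $0$. While $j<m$, write the current factor as $u_{j+1}+(v-u_{j+1})$ and branch on the two summands. Increase the counter in the branch that takes the difference. Once $j=m$, leave the remaining factors unchanged. A term of the expansion is determined by the positions of its differences, so $\binom rj\le T^j$ terms end with counter $j$.

Consider a term with $j<m$. Up to the order of its factors, it is the product of $(v-u_1)\otimes\cdots\otimes(v-u_j)$ and fixed unit vectors. Multiplying out gives $2^j$ terms, each a product of fixed unit vectors and at most $j$ copies of $v$. By the first hypothesis, each has integral against $p\,d\tau$ of norm at most $\eta$. All terms with $j<m$ together contribute at most $\sum_{j<m}(2T)^j\eta\le(2T)^m\eta$.

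A term with $j=m$ has norm $\omega(v)=\prod_{i=1}^m\|v-u_i\|$. This function vanishes on the support of the negative part of $\tau$. Therefore
\[
\Big(\int|p|\,\omega\,d|\tau|\Big)^2\le\int p^2\omega^2\,d|\tau|=\int p^2\omega^2\,d\tau=2^m\int p^2\prod_{i=1}^m(1-\IP{u_i}v)\,d\tau\le4^m\eta .
\]
The last step multiplies out the product and applies the second hypothesis to each of its $2^m$ terms. So the terms with $j=m$ contribute at most $(2T)^m\sqrt\eta$. Add the two bounds and use $\eta\le\sqrt\eta$.
\end{proof}

\subsection{Building the Chain}

Fix $\eps,\delta\in(0,1/2]$ and an integer $T\ge1$, and suppose that
\begin{equation}\label{eq:delta}
|c_t|\ge\delta\quad\text{for all even $t$ with }2\le t\le2T+2q .
\end{equation}
Set
\begin{equation}\label{eq:params}
m=2q,\qquad\eta=\frac{\eps^4}{(2T)^{2m+2}},\qquad D=\Big\lceil\frac{9(2m+1)}{\eta^2}\Big\rceil,\qquad\zeta_0=\frac{\delta\eta}{6\sqrt{2m+1}},
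\end{equation}
and assume $\zeta\le\zeta_0$. None of these numbers depends on $d$.

Let $\bar\mu$ be the average of $\mu$ and its image under $v\mapsto-v$. Its total variation is at most $1$, and its negative part is supported on at most $m$ points; we pad this list to exactly $m$ unit vectors. Its moment $\bar M_t$ equals $M_t$ for even $t$ and is zero for odd $t$.

\paragraph{Construction.}
For $s=1,\dots,T$ we choose $U_s$ as follows. Let $A_s=Q_{s-1}\otimes I_d$ and $a_s(v)=A_sv^{\otimes s}$, so that $\|a_s(v)\|\le1$. Let $G_s$ be the matrix formed by placing side by side the $2m+1$ blocks
\[
\int a_s(v)\,(v^{\otimes j})^\top d\bar\mu\quad(0\le j<m),\qquad
\int a_s(v)\,\big(a_s(v)\otimes v^{\otimes j}\big)^\top d\bar\mu\quad(0\le j\le m).
\]
When $q=0$ there is just one block, $\int a_sa_s^\top d\mu$.

The entries of these blocks are those of $(A_s\otimes I)\bar M_{s+j}$ and $(A_s\otimes A_s\otimes I)\bar M_{2s+j}$. So each block has the form $Q\bar M_t$, where $Q$ is a known chain map of width at most $D^2d^{m+2}$ and $1\le t\le2T+2q$. If $t$ is odd, the block is zero. If $t$ is even, we apply Theorem~\ref{thm:estimate} to fresh examples with
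\[
\alpha^2=\frac{\zeta_0^2}{30(2m+1)T},
\]
and divide the result by $c_t$. This produces an estimate $\tilde G_s$ of $G_s$. The rows of $U_s$ are the top $D_s=\min(D,D_{s-1}d)$ orthonormal eigenvectors of $\tilde G_s\tilde G_s^\top$.

\paragraph{Error analysis.}
We first check that the discarded directions meet the hypotheses of Lemma~\ref{lem:extrapolate}.

\begin{lemma}\label{lem:discard}
With probability at least $29/30$, we have $\|u^\top G_s\|\le\eta$ for every $s\le T$ and every unit vector $u$ with $U_su=0$.
\end{lemma}
\begin{proof}
There are at most $(2m+1)T$ calls to Theorem~\ref{thm:estimate}. Apply Markov's inequality to each, conditionally on the earlier ones. With probability at least $29/30$, all of them have error at most $\zeta_0$. By~\eqref{eq:lift} and~\eqref{eq:model}, $\|\hat f_t-c_tM_t\|\le\zeta_0$. So every block is estimated within $2\zeta_0/\delta$, and $\|\tilde G_s-G_s\|\le\eta/3$.

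If $D_s=D_{s-1}d$, there is no such $u$. Otherwise $D_s=D$. Each block of $G_s$ has norm at most $1$, so the $(D+1)$st singular value of $G_s$ is at most $\sqrt{(2m+1)/D}\le\eta/3$. That of $\tilde G_s$ is then at most $2\eta/3$. Hence $\|u^\top G_s\|\le\|u^\top\tilde G_s\|+\eta/3\le\eta$.
\end{proof}

\begin{theorem}\label{thm:chain}
Assume~\eqref{eq:delta} and $\zeta\le\zeta_0$. The construction takes time $\poly(\Lambda,1/\eps,1/\delta,(2dT)^{q+1})$. With probability at least $29/30$, its chain satisfies
\[
\|M_t-Q_t^\top Q_tM_t\|\le\eps
\]
for all even $t\le T$, and for all $t\le T$ if $q=0$.
\end{theorem}
\begin{proof}
The running time follows from~\eqref{eq:params} and Theorem~\ref{thm:estimate}. Assume the event of Lemma~\ref{lem:discard}. Let $\tau=\mu$ if $q=0$, and $\tau=\bar\mu$ otherwise. For the values of $t$ in the statement, $M_t=\int v^{\otimes t}d\tau$.

For $1\le s\le t$, define the matrix
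\[
Z_s=\int(I-U_s^\top U_s)\,a_s(v)\,\big(v^{\otimes(t-s)}\big)^\top d\tau .
\]
Since $Q_s=U_sA_s$, Pythagoras gives $\|Z_s\|^2=\|(Q_{s-1}\otimes I)M_t\|^2-\|(Q_s\otimes I)M_t\|^2$, where each identity acts on the remaining factors. Summing over $s$ gives
\begin{equation}\label{eq:telescope}
\sum_{s=1}^t\|Z_s\|^2=\|M_t\|^2-\|Q_tM_t\|^2=\|M_t-Q_t^\top Q_tM_t\|^2 .
\end{equation}

The integrand of $Z_s$ has rank at most one and norm at most $1$, so $\|Z_s\|_*\le1$. To bound the operator norm, take a unit vector $u$ with $U_su=0$, and put $p(v)=\IP u{a_s(v)}$. The blocks of $u^\top G_s$ are
\[
\int p(v)\,v^{\otimes j}d\bar\mu\quad(j<m)\qquad\text{and}\qquad\int p(v)\,a_s(v)\otimes v^{\otimes j}d\bar\mu\quad(j\le m),
\]
and each has norm at most $\eta$. Contracting a block of the second kind with $u$ gives $\int p^2v^{\otimes j}d\bar\mu$ and does not increase its norm. So $p$ and $\bar\mu$ satisfy the hypotheses of Lemma~\ref{lem:extrapolate}. When $q=0$, the only hypothesis is a bound on the integral of the even function $p^2$, so it holds for $\mu$ too. In both cases,
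\[
\|u^\top Z_s\|=\Big\|\int p(v)\,v^{\otimes(t-s)}d\tau\Big\|\le2(2T)^m\sqrt\eta .
\]
The columns of $Z_s$ lie in the kernel of $U_s$, so this bounds $\|Z_s\|_\op$. As $\|Z_s\|^2\le\|Z_s\|_\op\|Z_s\|_*$, the sum in~\eqref{eq:telescope} is at most $(2T)^{m+1}\sqrt\eta=\eps^2$.
\end{proof}

\section{Learning a Network from its Lifted Vector}\label{sec:learn}

It remains to estimate the coordinates of $\Phi(\mu)$ in the small feature space, and to turn them into a function that can be evaluated.

\subsection{General Activations}

\paragraph{Algorithm.}
Build the chain of Theorem~\ref{thm:chain}. Let $R_1=I_d$, and let $R_t=Q_t$ for the other $t\in\{0,\dots,T\}$. For each $t$, apply Theorem~\ref{thm:estimate} to fresh examples with $\alpha^2=\eps^2/(30(T+1))$, obtaining an estimate $b_t$ of $R_t\hat f_t$. Let $N=\lceil240/\eps^2\rceil$. Draw independent seeds $z^{t,1},\dots,z^{t,N}$ for each $S_t$, fix them, and return
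\[
\tilde F(x)=\sum_{t=0}^T\frac1N\sum_{j=1}^N\IP{b_t}{R_tS_t(x,z^{t,j})}.
\]
This is a polynomial of degree at most $T$ in $x$, and Lemma~\ref{lem:features}(c) evaluates it.

\begin{theorem}\label{thm:general}
Suppose that $\sum_tc_t^2\le1$, that $\sum_{t>T}c_t^2\le\eps^2$, and that~\eqref{eq:delta} holds. If $q>0$, suppose also that $c_t=0$ for odd $t\ge3$. Let the examples satisfy~\eqref{eq:model} with $\zeta\le\zeta_0$. Then $\|\tilde F-F\|_2\le5\eps$ with probability at least $9/10$. The number of examples, the running time and the time to evaluate $\tilde F$ are all
\[
\poly\big(\Lambda,\,1/\eps,\,1/\delta,\,(2dT)^{q+1}\big).
\]
\end{theorem}
\begin{proof}
The costs follow from Lemma~\ref{lem:features} and Theorems~\ref{thm:estimate} and~\ref{thm:chain}.

With probability at least $29/30$, we have $\|(I-R_t^\top R_t)c_tM_t\|\le|c_t|\eps$ for every $t\le T$. Indeed, each $t$ not covered by Theorem~\ref{thm:chain} has $R_t=I_d$ or $c_t=0$. By Markov's inequality, $\sum_t\|b_t-R_t\hat f_t\|^2\le\eps^2$ with probability at least $29/30$. Condition on a chain and on vectors $b_t$ for which both events hold.

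Write
\[
R_t^\top b_t-c_tM_t=R_t^\top(b_t-R_t\hat f_t)+R_t^\top R_t(\hat f_t-c_tM_t)-(I-R_t^\top R_t)c_tM_t .
\]
Taking $\ell_2$ norms over $t\le T$ gives $(\sum_t\|R_t^\top b_t-c_tM_t\|^2)^{1/2}\le\eps+\zeta+\eps\le3\eps$. The part of $F$ of degree above $T$ has norm at most $\eps$, because $\|M_t\|\le1$. So the function
\[
F^\circ=\sum_{t\le T}\IP{R_t^\top b_t}{H_t}
\]
satisfies $\|F^\circ-F\|_2\le4\eps$. Also $(\sum_t\|b_t\|^2)^{1/2}\le\|f\|_2+\eps\le1+\zeta+\eps\le2$.

For fixed $x$, the summands of $\tilde F(x)$ are independent over the choice of seeds. By Lemma~\ref{lem:features}(a), their sum has mean $F^\circ(x)$. Integrating its variance over $x$ and using Lemma~\ref{lem:features}(b),
\[
\E\|\tilde F-F^\circ\|_2^2\le\frac2N\sum_t\|b_t\|^2\le\frac{\eps^2}{30}.
\]
So $\|\tilde F-F^\circ\|_2\le\eps$ with probability at least $29/30$. A union bound over the three events finishes the proof.
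\end{proof}

\subsection{ReLU Networks}

By Lemma~\ref{lem:relu}, the ReLU meets the hypotheses of Theorem~\ref{thm:general} for every $q$, with
\[
T=\lceil1/\eps^2\rceil,\qquad\delta=\big(2\pi(2T+2q)^3\big)^{-1/2}.
\]
For these values, $\zeta_0\ge\eps^{O(q+1)}$. Replacing $\eps$ by $\eps/5$ proves the following.

\begin{theorem}\label{thm:relu}
There is an absolute constant $C$ such that the following holds for all $\eps\in(0,1/2]$. Let $F$ be a ReLU network of any width, with $W\le1$ and at most $q$ negative weights. Given examples satisfying~\eqref{eq:model} with $\zeta\le\eps^{C(q+1)}$, in time
\[
\poly(\Lambda)\cdot(d/\eps)^{O(q+1)}
\]
we can find a circuit $\tilde F$ such that $\|\tilde F-F\|_2\le\eps$ with probability at least $9/10$.
\end{theorem}

The case $q=0$ answers the question of Chen, Klivans and Meka. In that case we can also make the number of examples linear in $d$. As in~\cite{DKKZ}, we first project onto the leading eigenvectors of $M_2$.

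\begin{theorem}\label{thm:positive}
There is an absolute constant $C$ such that the following holds for all $\eps\in(0,1/2]$. Let $F$ be a sum of ReLUs of any width, with $W\le1$. Given $d\cdot\poly(\Lambda/\eps)$ examples satisfying~\eqref{eq:model} with $\zeta\le\eps^C$, in time $\poly(d,\Lambda,1/\eps)$ we can find a circuit $\tilde F$ such that $\|\tilde F-F\|_2\le\eps$ with probability at least $4/5$.
\end{theorem}
\begin{proof}
Let $T=\lceil1/\eps^2\rceil$ and $\lambda=\eps^4/(3T^2)$. Recall that $c_2=1/(2\sqrt\pi)$ and $H_2(x)=(xx^\top-I_d)/\sqrt2$. Put $y'=y\,\mathbf 1[|y|\le L]$ with $L=4\Lambda^2/(c_2\lambda)$. For $C$ large enough,
\[
\|\E[y'H_2(x)]-c_2M_2\|\le\zeta+\Lambda^2/L\le c_2\lambda/2 .
\]
For a unit vector $u$, the variable $y'(\IP ux^2-1)$ has subexponential norm $O(L)$. Apply Bernstein's inequality over a $1/4$-net of the sphere of size at most $9^d$. With $O(dL^2/\lambda^2)$ examples and probability at least $9/10$, the empirical mean $\tilde M$ of $y'H_2(x)/c_2$ then satisfies $\|\tilde M-M_2\|_\op\le\lambda$.

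Let the rows of $V$ be the top $r=\min(d,\lceil1/\lambda\rceil)$ orthonormal eigenvectors of $\tilde M$, and let $P=V^\top V$. The matrix $M_2$ is positive semidefinite with trace at most $1$, so all its eigenvalues after the first $r$ are at most $\lambda$. Hence every unit vector $u$ with $Vu=0$ has $\int\IP uv^2d\mu\le3\lambda$.

For $1\le t\le T$, let $Z=\int(I-P)v\,(v^{\otimes(t-1)})^\top d\mu$. Then $\|Z\|_*\le1$, and $\|Z\|_\op\le\sqrt{3\lambda}=\eps^2/T$ by Cauchy--Schwarz. In the positive semidefinite order, $I-P^{\otimes t}$ is at most the sum of the $t$ projections that apply $I-P$ to one factor. Since $M_t$ is symmetric,
\[
\|M_t-P^{\otimes t}M_t\|^2\le t\|Z\|^2\le\eps^2 .
\]
Conditioning on $Vx$ applies $P^{\otimes t}$ to the $t$th Hermite coefficient. With the tail bound of Lemma~\ref{lem:relu}, this gives $\|F-\E[F\mid Vx]\|_2\le2\eps$.

As a function of the standard Gaussian $Vx\in\R^r$, the function $\E[F\mid Vx]$ has Hermite coefficients $c_t\int(Vv)^{\otimes t}d\mu$, and $\E[y\mid Vx]$ is within $\zeta$ of it. So~\eqref{eq:lift} and~\eqref{eq:model} hold for the examples $(Vx,y)$, with a positive measure of mass at most $1$ on the unit ball of $\R^r$. For $q=0$, the proofs of Lemma~\ref{lem:discard} and Theorems~\ref{thm:chain} and~\ref{thm:general} use nothing else, by the last sentence of Lemma~\ref{lem:extrapolate}. Since $r=\poly(1/\eps)$, the algorithm learns $\E[F\mid Vx]$ within $5\eps$ from $\poly(\Lambda/\eps)$ further examples, with probability at least $9/10$. The total error is at most $7\eps$, and we finish by rescaling $\eps$.
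\end{proof}

\end{document}
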